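\documentclass[a4paper,12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{introtheorem}{Theorem}
\renewcommand{\theintrotheorem}{\Alph{introtheorem}}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\OK}{\mathcal O}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fd}{\mathfrak d}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fp}{\mathfrak p}
\newcommand{\eps}{\varepsilon}
\newcommand{\abs}[1]{\left\lvert #1\right\rvert}
\newcommand{\norm}[1]{\left\lVert #1\right\rVert}
\DeclareMathOperator*{\E}{\mathbb E}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\vol}{vol}

\title[Quadratic roots for prime power moduli]{Distribution of roots of quadratic congruences for prime power moduli}
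\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{11K38, 11L05, 11L07, 11L20}

\begin{document}
\begin{abstract}
We prove that the roots of an irreducible quadratic polynomial modulo $p^k$ are equidistributed, with a power saving, when $k$ is fixed and $p$ runs through the primes. The proof rests on weights which force the moduli of certain very short exponential sums to be friable.
\end{abstract}
\maketitle

\section{Introduction}
Let $f\in\Z[X]$ be an irreducible quadratic polynomial and let $k\geq1$. For half of all primes $p$ the polynomial $f$ has two roots in $\Z_p$. Reducing such a root modulo $p^k$ gives an integer
$$\nu=d_0+d_1p+\dots+d_{k-1}p^{k-1},\qquad 0\leq d_j<p,$$
and hence a point
\begin{equation}\label{point}
[p,\nu]=\left(\left\{\frac{\nu}{p}\right\},\left\{\frac{\nu}{p^2}\right\},\ldots,\left\{\frac{\nu}{p^k}\right\}\right)\in[0,1)^k .
\end{equation}
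Its $j$th coordinate is within $1/p$ of $d_{j-1}/p$. We ask how these points are spread out as $p$ varies.

For $k=1$ the answer is a theorem of Duke, Friedlander and Iwaniec \cite{dfi}, extended to positive discriminants by T\'oth \cite{toth}: the fractions $\nu/p$ are equidistributed. The discrepancy was estimated by Homma \cite{homma}. Earlier Hooley \cite{hooley1,hooley2} had proved equidistribution when the modulus runs through all integers; see also Kowalski and Soundararajan \cite{ks}. The moduli $p^k$ with $k\geq2$ are too sparse to be detected by these results, and as far as we know their case has been open, even for $X^2+1$ modulo $p^2$. In this paper we settle it for all $f$ and $k$.

The proof in \cite{dfi} uses Poincar\'e series. It starts from the fact that a root of $X^2+1$ modulo $n=a^2+b^2$, divided by $n$, is close to a Kloosterman fraction with denominator $b$. For a root modulo $n^k$ the denominator becomes $b^{2k-1}$, while $a$ still runs through an interval of length about $b$. Completing such a sum gives nothing. A similar difficulty occurs in work on the Pell equation \cite{fouvry,xi}. We get around it by changing the direction of summation until the denominator has only small prime factors.

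Let $\mathcal R_k(x)$ be the set of pairs $(p,\nu)$ with $p\leq x$ prime, $0\leq\nu<p^k$ and $f(\nu)\equiv0\pmod{p^k}$. We have $\#\mathcal R_k(x)\sim x/\log x$. The main result is as follows.

\begin{introtheorem}\label{main}
There is a $\delta>0$, depending only on $k$, such that for every box $B\subseteq[0,1)^k$
$$\frac{\#\{(p,\nu)\in\mathcal R_k(x)\mid [p,\nu]\in B\}}{\#\mathcal R_k(x)}=\vol(B)+O_{f,k}(x^{-\delta}).$$
In particular $\nu/p^k$ is equidistributed, and the normalized digits $d_0/p,\ldots,d_{k-1}/p$ are asymptotically uniform and independent.
\end{introtheorem}

There is a companion result for Kloosterman sums. Let $a,b$ be integers such that $ab$ is not a square, and let $k\geq2$. For $p\nmid 2ab$ the sum $S(a,b;p^k)$ vanishes if $\left(\frac{ab}{p}\right)=-1$. Otherwise we may write $S(a,b;p^k)=2p^{k/2}\cos\vartheta_p$ with $\vartheta_p\in[0,\pi]$.

\begin{introtheorem}\label{kloosterman}
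There is a $\delta>0$, depending only on $k$, such that for every interval $I\subseteq[0,\pi]$
$$\frac{\#\{p\leq x\mid \left(\frac{ab}{p}\right)=1,\ \vartheta_p\in I\}}{\#\{p\leq x\mid \left(\frac{ab}{p}\right)=1\}}=\frac{\abs{I}}{\pi}+O_{a,b,k}(x^{-\delta}).$$
\end{introtheorem}

This is the analogue for the moduli $p^k$ of Katz's horizontal Sato--Tate conjecture \cite{katz}. We have nothing to say about that conjecture itself, nor about polynomials of higher degree.

The proofs take place in the field $K=\Q(\theta)$, where $f(\theta)=0$. Let $\OK$ be its ring of integers and $\Delta$ its discriminant. We fix a positive integer $S$ divisible by $\Delta$ and by the leading coefficient and the discriminant of $f$. We take $S$ so divisible that every narrow ideal class contains an integral ideal composed of primes dividing $S$. An integral ideal $\fa$ is called \emph{admissible} if it is prime to $S$ and to its conjugate $\bar\fa$. In that case $\theta\equiv\nu(\fa)\pmod{\fa^k}$ for an integer $\nu(\fa)$ which is unique modulo $(N\fa)^k$. Given a character $\xi$ of the narrow ray class group modulo $S$, and $h\in\Z^k$ with $h_k\neq0$, we put
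$$F(\fa)=\xi(\fa)\,e\Bigg(\sum_{j=1}^k\frac{h_j\nu(\fa)}{(N\fa)^j}\Bigg),\qquad e(z)=e^{2\pi iz}.$$
For other ideals we put $F(\fa)=0$. We write $\norm h=\max\abs{h_j}$. The first step is an estimate for linear sums.

\begin{introtheorem}\label{linear}
There is a $\delta=\delta(k)>0$ such that
$$\sum_{N\fn\leq Z}F(\fm\fn)\ll\frac{x^{1-\delta}}{N\fm}$$
whenever $\norm h\leq x^\delta$, $N\fm\leq x^\delta$ and $Z\leq x/N\fm$.
\end{introtheorem}

The range of $\fm$ is very short. We make up for this by estimating bilinear sums in all ranges.

\begin{introtheorem}\label{bilinear}
For every $\varpi>0$ there is a $\delta=\delta(k,\varpi)>0$ with the following property. If $M_1,M_2\geq x^\varpi$, $M_1M_2\leq4x$, $\norm h\leq x^\delta$ and $\abs{a_\fm},\abs{b_\fn}\leq1$, then
$$\sum_{N\fm\leq M_1}\sum_{N\fn\leq M_2}a_\fm b_\fn F(\fm\fn)\ll M_1M_2x^{-\delta}.$$
\end{introtheorem}

To prove these two theorems we let the generators of $\fm$ and $\fn$ move along lines in $\OK$. On a line, $F$ is essentially periodic, with a period built from a resultant. If the resultant is friable, the $q$-analogue of van der Corput's method \cite{hb1,gr} gives cancellation although the line is much shorter than the period. Heath-Brown \cite{hb2} used that method for the roots of $X^3+2$, keeping only those lines on which the modulus factors well. We cannot afford to discard any points. The new ingredient is a weight, supported on lines with friable resultant, which covers almost all points evenly. The arbitrary coefficients are removed by a box norm, in the spirit of \cite{gs}. No automorphic forms are used.

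Vaughan's identity then leads to a bound for the Weyl sums over primes.

\begin{introtheorem}\label{primes}
There is a $\delta=\delta(k)>0$ such that for $\norm h\leq x^\delta$
$$\sum_{N\fp\leq x}F(\fp)\ll x^{1-\delta}.$$
\end{introtheorem}

Theorems \ref{main} and \ref{kloosterman} are deduced from this in the last section. The exponents we obtain are very small, and we have not tried to optimize them.

\section{Products of periodic functions}
We begin with the form of van der Corput's method that we shall need. The symbol $\E$ denotes an average over a finite set. If $g$ has period $m$ and $r\geq1$, the Gowers norm of $g$ is given by
$$\norm g_{U^r}^{2^r}=\E_{t\in\Z/m\Z}\ \E_{u\in(\Z/m\Z)^r}\prod_{\omega\in\{0,1\}^r}\mathcal C^{\abs\omega}g(t+\omega\cdot u),$$
where $\mathcal C$ is complex conjugation. It does not depend on the choice of period.

\begin{lemma}\label{vdc}
Let $g,g_1,\ldots,g_r$ be functions on $\Z$, bounded by $1$, with periods $m,m_1,\ldots,m_r\leq Y$. Assume $(m,m_1\cdots m_r)=1$. Then
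$$\Big|\E_{1\leq t\leq T}g(t)g_1(t)\cdots g_r(t)\Big|\leq\norm g_{U^r}+O(rY^2/T).$$
\end{lemma}
\begin{proof}
Replace $t$ by $t+m_1u_1+\dots+m_ru_r$ and average over $0\leq u_i<m$. This changes the average by $O(rY^2/T)$. For fixed $t$ the factor $g_i$ is now independent of $u_i$. Hence $r$ applications of the Cauchy--Schwarz inequality (see \cite[Appendix B]{gt}) bound the average over $u$ by the box norm of $u\mapsto g(t+\sum m_iu_i)$. As each $m_iu_i$ runs through all classes modulo $m$, this box norm is $\norm g_{U^r}$.
\end{proof}

For a prime $p$ let $\psi_p$ be the character of $\Q_p$ which is trivial on $\Z_p$ and agrees with $e(\cdot)$ on $\Z[1/p]$. The case $n=1$ of the next lemma is of the type studied in \cite{fkm}.

\begin{lemma}\label{gowers}
Let $\ell$ be a prime, $n\geq1$, $d\leq2$ and
$$G(t)=\sum_{i=1}^d\sum_{j=1}^k\frac{\gamma_{ij}}{(t-t_i)^j},\qquad t_i,\gamma_{ij}\in\Z_\ell .$$
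Assume that $\gamma_{11}$ is a unit and that all other $\gamma_{ij}$ lie in $\ell\Z_\ell$. Let $g$ be bounded by $1$, with period a power of $\ell$. Assume that $g(t)=\psi_\ell(G(t)/\ell^n)$ outside at most four classes modulo $\ell$, which include those of the $t_i$. Then $\norm g_{U^r}^{2^r}\ll_r\ell^{-1/2}$.
\end{lemma}
\begin{proof}
At a cost of $O(1/\ell)$ we may assume that the $2^r$ numbers $\omega\cdot u$ are distinct modulo $\ell$. At the same cost we omit those $t$ for which some $t+\omega\cdot u$ lies in an excluded class. We must then average $\psi_\ell(G_u(t)/\ell^n)$ over $t$, where
$$G_u(t)=\sum_\omega(-1)^{\abs\omega}G(t+\omega\cdot u)\equiv\gamma_{11}\sum_\omega\frac{(-1)^{\abs\omega}}{t+\omega\cdot u-t_1}\pmod\ell .$$
The right-hand side has $2^r$ distinct simple poles modulo $\ell$. If $n=1$, Weil's bound \cite{weil} shows that the average is $O(\ell^{-1/2})$. If $n\geq2$ we have
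$$G_u(t+\ell^{n-1}v)\equiv G_u(t)+\ell^{n-1}vG_u'(t)\pmod{\ell^n}.$$
Averaging over $v$ leaves only those $t$ with $G_u'(t)\equiv0\pmod\ell$. Modulo $\ell$ the derivative is a nonzero rational function of bounded degree, so these $t$ lie in $O(1)$ classes. The average is then $O(1/\ell)$.
\end{proof}

\section{The roots along a polynomial}\label{along}
In this section we describe $F$ on the values of a linear or quadratic polynomial, and we estimate the resulting short sums.

For $\alpha\in K$ we let $\abs\alpha$ be the larger of its absolute values in the two embeddings of $K$. If $K$ is imaginary, ``totally positive'' means nonzero. From now on $x$ is large, $\tau>0$ is fixed, and
$$y=x^\tau,\qquad H=y^{1/5},\qquad E=500k^2,\qquad\norm h\leq y.$$
Implied constants may depend on $f,k,S,\tau,\eps$ and on the ideal $\fc$ below. The letter $c$ stands for positive constants depending only on $k$ and $\tau$.

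For $\fp\mid p$ put $\psi_\fp=\psi_p\circ\Tr_{K_\fp/\Q_p}$. This character is trivial on the $\fp$-adic integers, and
\begin{equation}\label{product}
\prod_\fp\psi_\fp(\beta)=e(\Tr\beta)\qquad(\beta\in K).
\end{equation}
If $\fa$ is admissible, each prime $p\mid N\fa$ lies below exactly one $\fp\mid\fa$, and $K_\fp=\Q_p$. Therefore
\begin{equation}\label{local}
e\left(\frac{\nu(\fa)}{(N\fa)^j}\right)=\prod_{\fp\mid\fa}\psi_\fp\left(\frac{\theta}{(N\fa)^j}\right)\qquad(1\leq j\leq k).
\end{equation}

We pass from ideals to numbers. Fix an integral ideal $\fc$ composed of primes dividing $S$, and put $c_j=h_j(N\fc)^j$. If $\alpha\in\fc$ and $\alpha\fc^{-1}$ is prime to $S$, let $\xi_0(\alpha)=\xi(\alpha'\fc^{-1})$, where $\alpha'$ is totally positive and $\alpha'\equiv\alpha\pmod{S\fc}$. Otherwise let $\xi_0(\alpha)=0$. This function has period $SN\fc$. If $\fa=\alpha\fc^{-1}$ is admissible we define
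$$s(\alpha)=\xi_0(\alpha)\prod_{\fp\mid\fa}\psi_\fp\Bigg(\theta\sum_{j=1}^k\frac{c_j}{(N\alpha)^j}\Bigg),$$
and for all other $\alpha\in\OK$ we put $s(\alpha)=0$. By (\ref{local}),
\begin{equation}\label{sF}
s(\alpha)=F(\alpha\fc^{-1})\qquad\text{for totally positive }\alpha\in\fc .
\end{equation}

Let $A\in\OK[t]$ have degree $d\in\{1,2\}$, and let $\bar A$ be the conjugate polynomial. Assume that
$$Q=\Res(A,\bar A)\neq0,\qquad\text{and put}\quad q=\abs{NQ}.$$
We note that $\bar Q=\pm Q$. By the uniqueness of partial fractions we have
\begin{equation}\label{partial}
\frac1{(A\bar A)^j}=P_j+\bar P_j,\qquad P_j=\frac{V_j}{Q^{j^2}A^j},\qquad\deg V_j<dj .
\end{equation}
Since $\Res(A^j,\bar A^j)=Q^{j^2}$, Cramer's rule shows that the coefficients of $V_j$ are, up to sign, minors of order $2dj-1$ of the Sylvester matrix of $A^j$ and $\bar A^j$. In particular $V_j\in\OK[t]$. We put
$$R=\theta\sum_{j=1}^kc_jP_j,\qquad R^*=\theta\sum_{j=1}^kc_j\bar P_j,\qquad S_1=S(N\fc)^{2k}.$$

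\begin{lemma}\label{factor}
For integers $t$ with $A(t)\neq0$ we have
$$s(A(t))=\xi_0(A(t))\,e(\Tr R(t))\prod_{p\mid Sq}g_p(t).$$
Here $g_p$ is a function on $\Z$, bounded by $1$, whose period divides the $p$-part of $S_1q^{k^2}$. If $p\nmid S\cdot NA(t)$ then $g_p(t)=\psi_p(-\Tr R(t))$.
\end{lemma}
\begin{proof}
If $p\mid S$, call $t$ good at $p$ when $v_\fp(A(t))=v_\fp(\fc)$ for all $\fp\mid p$. If $p\nmid S$, call $t$ good at $p$ when no $\fp\mid p$ divides both $A(t)$ and $\bar A(t)$. Then $A(t)\fc^{-1}$ is admissible exactly when $t$ is good at every $p$.

Put $g_p(t)=0$ if $t$ is not good at $p$. Otherwise put $g_p(t)=\prod_{\fp\mid p}\phi_\fp(t)$, where
$$\phi_\fp(t)=\begin{cases}\psi_\fp(R^*(t))&\text{if }p\nmid S\text{ and }\fp\mid A(t),\\ \psi_\fp(-R(t))&\text{otherwise.}\end{cases}$$
The argument of $\psi_\fp$ in the definition of $s(A(t))$ is $R(t)+R^*(t)$. Applying (\ref{product}) to $R(t)$ we get the stated formula, with the product taken over all $p$.

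In either case the argument of $\psi_\fp$ in $\phi_\fp(t)$ has the form
$$\frac{\theta\,\Pi(t)}{Q^{k^2}D(t)^k},\qquad\Pi\in\OK[t],\quad D\in\{A,\bar A\},\quad v_\fp(D(t))\leq v_\fp(N\fc).$$
If $p\nmid Sq$ this is $\fp$-integral, and every $t$ is good because $Q$ lies in the ideal generated by $A$ and $\bar A$. So $g_p=1$ for these $p$.

Now let $p\mid Sq$, and let $t\equiv t'$ modulo the $p$-part of $S_1q^{k^2}$. Then $t$ is good if and only if $t'$ is, and the same case applies to both. The two arguments differ by an element of
$$\frac{\theta(t-t')}{Q^{k^2}D(t)^kD(t')^k}\,\OK,$$
which is $\fp$-integral since $S\theta\in\OK$ and $Q\mid q$. This proves the periodicity. The last claim is clear from the definition.
\end{proof}

Next we show that the factor $e(\Tr R(t))$ is harmless.

\begin{lemma}\label{arch}
Let $A=\sum a_nt^n$, let $T$ be a positive integer and let $X\geq1$. Assume that for all $n$ and all integers $1\leq t\leq T$
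\begin{equation}\label{size}
\abs{a_n}T^n\leq X,\qquad T^{d^2}\abs Q\geq X^{2d}y^{-100},\qquad\abs{NA(t)}\geq X^2y^{-100}.
\end{equation}
Then $\abs{R(t)}\ll y^{201k^2}X^{-2}$ for these $t$.
\end{lemma}
\begin{proof}
Apply (\ref{partial}) to the polynomial $A(Tt)$. Its coefficients are at most $X$ and its resultant is $T^{d^2}Q$. By uniqueness the fraction obtained is $P_j(Tt)$. The relevant minors are $O(X^{j(2dj-1)})$. By (\ref{size}), $A(t)$ has absolute value $\gg Xy^{-100}$ in both embeddings. Hence for $1\leq t\leq T$
$$\abs{P_j(t)}\ll X^{j(2dj-1)}\left(X^{2d}y^{-100}\right)^{-j^2}\left(Xy^{-100}\right)^{-j}=y^{100(j^2+j)}X^{-2j}.$$
Since $c_j\ll y$ the result follows.
\end{proof}

All the cancellation will come from a single prime. It is here that we use $\theta\notin\Q$.

\begin{lemma}\label{oneprime}
Assume that $A$ is a product of linear factors over $K$. Let $\ell>2k$ be a split prime with $\ell^2\,\|\,q$. Assume that $\ell$ divides neither $Sh_k$ nor the norm of the leading coefficient of $A$. Then $\norm{g_\ell}_{U^r}^{2^r}\ll_r\ell^{-1/2}$.
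\end{lemma}
\begin{proof}
Embed $K$ in $\Q_\ell$. The roots $t_i$ of $A$ and $t_i'$ of $\bar A$ lie in $\Z_\ell$. Since $\bar Q=\pm Q$ we have $v_\ell(Q)=1$. So one of the differences $t_i-t'_{i'}$, say $\pi=t_1-t_1'$, has valuation $1$, and the others are units. If $d=2$ it follows that $t_1-t_2$ is a unit too, since otherwise $t_2\equiv t_1'\pmod\ell$.

Let $t$ be incongruent modulo $\ell$ to all these roots. By (\ref{partial}),
$$\Tr R(t)=(\theta-\bar\theta)\sum_jc_jP_j(t)+\bar\theta\sum_j\frac{c_j}{(NA(t))^j},$$
and the last sum is $\ell$-integral. Thus $g_\ell(t)=\psi_\ell(G(t)/\ell^{2k-1})$ with
$$G=-\ell^{2k-1}(\theta-\bar\theta)\sum_jc_jP_j .$$

Now $P_j$ is the sum of the principal parts of $(A\bar A)^{-j}$ at the $t_i$. The principal part at $t_2$ has coefficients in $\Z_\ell$. At $t_1$ we put $u=t-t_1$ and write
$$(A\bar A)^{-j}=u^{-j}(u+\pi)^{-j}D(u)^{-j},\qquad D\in\Z_\ell[u],\quad D(0)\in\Z_\ell^\times.$$
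Expanding $(u+\pi)^{-j}$, we see that for $1\leq m\leq j$ the coefficient of $u^{-m}$ lies in $\pi^{m-2j}\Z_\ell$. The coefficient of $u^{-1}$ is congruent to
$$(-1)^{j-1}\binom{2j-2}{j-1}D(0)^{-j}\pi^{1-2j}$$
modulo $\pi^{2-2j}\Z_\ell$. As $\theta-\bar\theta$, $c_k$ and $\binom{2k-2}{k-1}$ are units, the coefficient of $(t-t_1)^{-1}$ in $G$ is a unit and all its other coefficients lie in $\ell\Z_\ell$. We may therefore apply Lemma \ref{gowers} with $n=2k-1$.
\end{proof}

\begin{prop}\label{short}
Let $T\geq y^E$ be an integer and let $y^E\leq X\leq x^2$. Let $A_1,\ldots,A_m\in\OK[t]$, $m\leq4$, have degree $d\in\{1,2\}$ and be products of linear factors over $K$. Let $q_i=\abs{N\Res(A_i,\bar A_i)}$. Assume that
\begin{enumerate}
\item[(i)] every $A_i$ satisfies (\ref{size});
\item[(ii)] every prime power dividing some $q_i$ is at most $y^{100}$;
\item[(iii)] there is a split prime $\ell\in(y,2y]$ with $\ell^2\,\|\,q_1$ which divides neither $q_2\cdots q_m$ nor the norm of the leading coefficient of $A_1$.
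\end{enumerate}
Then for any $e_2,\ldots,e_m\in\{0,1\}$
$$\E_{1\leq t\leq T}s(A_1(t))\prod_{i=2}^m\mathcal C^{e_i}s(A_i(t))\ll y^{-c}.$$
\end{prop}
\begin{proof}
We apply Lemma \ref{factor} to each $A_i$. By Lemma \ref{arch} the factors $e(\Tr R(t))$ are $1+O(1/y)$. What remains is the function $g_\ell$ belonging to $A_1$, multiplied by functions whose periods are prime to $\ell$. By (ii) all the periods are at most $Y_1=S_1y^{100k^2}$.

For each $i$ the product of the periods of the $g_p$ divides $S_1q_i^{k^2}$, and $q_i\ll X^{4d}\leq x^{16}$. We multiply the $g_p$ other than $g_\ell$ together in groups, closing a group as soon as the product of its periods exceeds $Y_1$. Together with the factors $\xi_0$ this gives $r$ functions with periods at most $Y_1^2$ and prime to $\ell$, where $r$ is bounded in terms of $k$ and $\tau$. By Lemmas \ref{vdc} and \ref{oneprime} the average is
$$\ll y^{-1/2^{r+1}}+Y_1^4/T+1/y\ll y^{-c}.\qedhere$$
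\end{proof}

\section{Weights supported on friable numbers}
We now construct the weights which will provide condition (ii) of Proposition \ref{short}. Let $\mathcal A$ be either $\Z$ or $\OK$, and let $n$ be its rank over $\Z$. For $\mathcal A=\Z$ we put $N\beta=\beta$.

Let $y^{10}\leq X\leq x^2$, and let $r$ be the largest integer with $(2y)^r\leq(X/y)^n$. Then $1\leq r\ll1$. Let $\mathcal D$ be the set of products of $r$ prime ideals of $\mathcal A$ whose norms are distinct rational primes in $(y,2y]$ which split in $K$. By the choice of $r$,
\begin{equation}\label{normd}
X^ny^{-3}\ll N\fd\leq(X/y)^n\qquad(\fd\in\mathcal D).
\end{equation}
By the prime ideal theorem $\sigma=\sum_{\fd\in\mathcal D}1/N\fd\gg(\log y)^{-r}$. We define $w=w^{\mathcal A}_X$ by $w(0)=0$ and
$$w(\beta)=\frac1\sigma\,\#\{\fd\in\mathcal D\mid\beta\in\fd\}\qquad(\beta\in\mathcal A,\ \beta\neq0).$$

\begin{lemma}\label{support}
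We have $w(\beta)\ll x^\eps$ for $\abs\beta\leq x^3$. If $w(\beta)\neq0$ and $\abs\beta\leq yX$, then $\abs{N\beta}\gg X^ny^{-3}$, some split prime in $(y,2y]$ divides $N\beta$, and every prime power dividing $N\beta$ is $O(y^6)$.
\end{lemma}
\begin{proof}
The first claim is the divisor bound. If $\beta\in\fd$ then by (\ref{normd}) the integer $N\beta/N\fd$ is $O(y^{n+3})$. Since $N\fd$ is squarefree with prime factors in $(y,2y]$, the other claims follow.
\end{proof}

The ideals in $\mathcal D$ are slightly smaller than the range of $\beta$. Because of this we can compute two-point correlations of $w$ by counting lattice points.

\begin{lemma}\label{correlation}
Let $\mathcal K$ be a fixed convex body in $\mathcal A^2\otimes\R$ and let $\mathcal B=\mathcal A^2\cap X\mathcal K$. Let $\phi_1,\phi_2$ be independent $\mathcal A$-linear forms on $\mathcal A^2$ with coefficients $O(H)$. Then
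$$\E_{u\in\mathcal B}w(\phi_1(u))=1+O(H/y),\qquad\E_{u\in\mathcal B}w(\phi_1(u))w(\phi_2(u))=1+O(H/y).$$
\end{lemma}
\begin{proof}
Let $g$ be the matrix of $(\phi_1,\phi_2)$, and let $\fd_1,\fd_2\in\mathcal D\cup\{\mathcal A\}$. Since $0<\abs{N\det g}\ll H^4=y^{4/5}$, the matrix $g$ is invertible modulo $\fd_1\fd_2$. The lattice
$$\Lambda=\{u\in\mathcal A^2\mid\phi_1(u)\in\fd_1,\ \phi_2(u)\in\fd_2\}$$
therefore has index $N\fd_1N\fd_2$.

An ideal $\fd$ has covolume $\asymp N\fd$, and its nonzero elements satisfy $\abs\beta\geq(N\fd)^{1/n}$. By Minkowski's second theorem it has a basis of size $O((N\fd)^{1/n})$. Now $\Lambda$ contains the image of $\fd_1\times\fd_2$ under the adjugate of $g$. By (\ref{normd}) it therefore has a fundamental domain of diameter $O(HX/y)$. It follows that
$$\#(\Lambda\cap\mathcal B)=\frac{\#\mathcal B}{N\fd_1N\fd_2}\,(1+O(H/y)),$$
and that only a proportion $O(H/y)$ of these points satisfy $\phi_1(u)\phi_2(u)=0$. We sum over $\fd_1\in\mathcal D$, taking $\fd_2=\mathcal A$ for the first claim and summing over $\fd_2\in\mathcal D$ for the second.
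\end{proof}

Let $B(X)=\{\alpha\in\OK\mid\abs\alpha\leq X\}$ and $B^*(X)=B(X)\setminus\{0\}$. We write
$$\det(\alpha,\beta)=\frac{\alpha\bar\beta-\bar\alpha\beta}{\sqrt\Delta}.$$
Up to sign this is the determinant with respect to a $\Z$-basis of $\OK$.

\begin{lemma}\label{variance}
Let $X,X'\in[y^{10},x^2]$, and let $\rho,\rho_1,\rho_2$ run through $B^*(H)$. Each of the following averages is $O(x^\eps/H)$:
\begin{gather}
\label{v1}\E_{\gamma\in B(X)}\Big|\E_\rho w^\Z_X(\det(\gamma,\rho))-1\Big|^2,\\
\label{v2}\E_{\gamma\in B(X)}\ \E_{\gamma'\in B(X')}\Big|\E_\rho w^\Z_X(\det(\gamma,\rho))\,w^\Z_{X'}(\det(\gamma',\bar\rho))-1\Big|^2,\\
\label{v3}\E_{\zeta,\zeta'\in B(X)}\Big|\E_{\rho_1,\rho_2}w^\OK_X(\rho_2\zeta-\rho_1\zeta')-1\Big|^2.
\end{gather}
\end{lemma}
\begin{proof}
We expand the squares. In (\ref{v1}) we identify $\OK$ with $\Z^2$. The forms $\det(\cdot,\rho)$ and $\det(\cdot,\rho')$ are independent unless $\rho'\in\Q\rho$, which happens for a proportion $O(1/H)$ of the pairs. These pairs contribute $O(x^\eps/H)$ by Lemma \ref{support}. To the other pairs, and to the linear terms, we apply Lemma \ref{correlation}. In (\ref{v2}) the averages over $\gamma$ and $\gamma'$ factor for fixed $\rho,\rho'$, and the same argument applies to each. In (\ref{v3}) we use Lemma \ref{correlation} with $\mathcal A=\OK$. Here two forms are dependent only if $\rho_1\rho_2'=\rho_1'\rho_2$, which happens for a proportion $O(H^{-2})$ of the quadruples.
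\end{proof}

\section{Linear and bilinear sums}
We now combine the two preceding sections. The linear case shows the mechanism in its simplest form.

\begin{prop}\label{typeone}
Let $y^{2E}\leq L\leq x$ and $\mu\in B^*(y^{1/2})$. Let $\mathcal R$ be the set of points of $B(L)$ lying in some convex subset of $K\otimes\R$. Then
$$\sum_{\lambda\in\mathcal R}s(\lambda\mu)\ll L^2y^{-c}.$$
\end{prop}
\begin{proof}
Let $w=w^\Z_L$. By (\ref{v1}) and the Cauchy--Schwarz inequality the sum is
$$\E_{\kappa\in B^*(H)}\sum_{\lambda\in\mathcal R}w(\det(\lambda,\kappa))s(\lambda\mu)+O(L^2x^\eps H^{-1/2}).$$
Put $T=\lfloor L/y^3\rfloor$. For $1\leq t\leq T$ the shift $\lambda\mapsto\lambda+t\kappa$ does not change the weight, and it changes $\mathcal R$ by $O(L^2/y^2)$ points. So it is enough to bound
\begin{equation}\label{lines}
\E_\kappa\ \E_{\lambda\in B(L)}w(\det(\lambda,\kappa))\Big|\E_{1\leq t\leq T}s(A(t))\Big|,\qquad A(t)=(\lambda+t\kappa)\mu .
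\end{equation}

We discard those $\lambda$ which have absolute value less than $L/y$ in some embedding. We also discard those for which $\ell^2\mid\det(\lambda,\kappa)$ for some prime $\ell\in(y,2y]$. As $\kappa\not\equiv0\pmod\ell$, each $\ell$ accounts for a proportion $O(\ell^{-2})$. The discarded $\lambda$ therefore contribute $O(x^\eps/y)$.

For the remaining $\lambda$ with nonzero weight we apply Proposition \ref{short} with $m=1$ and $X=Ly$. We have
$$Q=\pm\sqrt\Delta\,N(\mu)\det(\lambda,\kappa),\qquad\abs{N\mu}\leq y,\qquad\abs{N\kappa}\leq y .$$
Conditions (ii) and (iii) follow from Lemma \ref{support}. That lemma also gives $T\abs Q\gg X^2y^{-8}$, and we have $\abs{NA(t)}\gg X^2y^{-4}$ because $\abs{t\kappa}\leq L/y^2$. Hence (i) holds, and (\ref{lines}) is $O(x^\eps y^{-c})$. We conclude by taking $\eps$ small.
\end{proof}

In the bilinear case the resultant has three factors which must be made friable at the same time. We arrange this by building the directions as products.

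\begin{prop}\label{typetwo}
Let $L,M\geq y^{2E}$ and $LM\leq x$. Let $a$ and $b$ be functions bounded by $1$ and supported on $B^*(L)$ and $B^*(M)$. Then
$$\Sigma=\sum_{\lambda,\mu}a(\lambda)b(\mu)s(\lambda\mu)\ll L^2M^2y^{-c}.$$
\end{prop}
\begin{proof}
\emph{Step 1: inserting the weight.} Put
\begin{gather*}
T=\lceil y^E\rceil,\qquad T_0=y^4T,\qquad L_0=L/T_0,\qquad M_0=M/T_0,\\
X_1=HLL_0,\qquad X_2=HMM_0,\qquad X_3=LM/T_0,
\end{gather*}
and let $w_1=w^\Z_{X_1}$, $w_2=w^\Z_{X_2}$, $w_3=w^\OK_{X_3}$. Let
$$\mathbf v=(\rho,\rho_1,\rho_2,\kappa_0,\eta_0)\in B^*(H)^3\times B^*(L_0)\times B^*(M_0).$$
To $\mathbf v$ we attach the directions $\kappa=\rho\rho_1\kappa_0$ and $\eta=\bar\rho\bar\rho_2\eta_0$. We put $z=\lambda\bar\eta-\kappa\bar\mu$ and
$$W(\lambda,\mu)=w_1(\det(\lambda,\kappa))\,w_2(\det(\mu,\eta))\,w_3(z/\rho).$$
This weight is unchanged by the shift $(\lambda,\mu)\mapsto(\lambda+\kappa,\mu+\eta)$. We claim that
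\begin{equation}\label{insert}
\Sigma=\E_{\mathbf v}\sum_{\lambda,\mu}a(\lambda)b(\mu)s(\lambda\mu)W(\lambda,\mu)+O(L^2M^2x^\eps H^{-1/2}).
\end{equation}

Write $W-1=(w_3-1)+w_3(w_1w_2-1)$. We have
$$z/\rho=\rho_2\zeta-\rho_1\zeta',\qquad\zeta=\lambda\bar\eta_0,\quad\zeta'=\kappa_0\bar\mu .$$
There are $\asymp X_3^2$ pairs $(\lambda,\eta_0)$, and each $\zeta\in B^*(X_3)$ comes from $O(x^\eps)$ of them. This follows from the divisor bound for ideals, since a principal ideal has $O(\log x)$ generators of size at most $x$. The same holds for $\zeta'$. So the distribution of $(\zeta,\zeta')$ is at most $O(x^\eps)$ times the uniform distribution on $B(X_3)^2$. Averaging first over $\rho_1,\rho_2$ and using (\ref{v3}), we see that the term $w_3-1$ is absorbed by the error in (\ref{insert}).

In the other term $w_3(z/\rho)$ is $O(x^\eps)$ and does not depend on $\rho$. Moreover
$$\det(\lambda,\kappa)=\det(\gamma,\rho),\qquad\det(\mu,\eta)=\det(\gamma',\bar\rho),$$
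where $\gamma=\lambda\bar\rho_1\bar\kappa_0$ and $\gamma'=\mu\rho_2\bar\eta_0$. As before, the distribution of $(\gamma,\gamma')$ is at most $O(x^\eps)$ times the uniform one on $B(X_1)\times B(X_2)$. Averaging first over $\rho$ and using (\ref{v2}) proves (\ref{insert}).

\emph{Step 2: removing the coefficients.} Let $\Sigma'$ be the main term in (\ref{insert}). Let $m,n$ run through the integers in $[1,yT]$, so that $\abs{m\kappa}\leq L/y^2$ and $\abs{n\eta}\leq M/y^2$. Put
$$J(m,n)=W(\lambda+m\kappa,\mu+n\eta)\,s\big((\lambda+m\kappa)(\mu+n\eta)\big).$$
Shifting the variables gives
$$\Sigma'=\E_{\mathbf v}\sum_{\lambda\in B(2L)}\sum_{\mu\in B(2M)}\E_{m,n}a(\lambda+m\kappa)b(\mu+n\eta)J(m,n).$$
By two applications of the Cauchy--Schwarz inequality in $m$ and $n$, followed by H\"older's inequality,
$$\abs{\frac{\Sigma'}{L^2M^2}}^4\ll\E_{\mathbf v,\lambda,\mu}\ \E_{m,m',n,n'}J(m,n)\overline{J(m',n)}\,\overline{J(m,n')}J(m',n').$$
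We add the same $t\in[1,T]$ to $m,m',n,n'$ and average over $t$. This costs $O(x^\eps/y)$, and it leaves the four values of $W$ unchanged. Let
$$A_1(t)=(\lambda+(m+t)\kappa)(\mu+(n+t)\eta),\qquad z_1=z+(m-n)\kappa\bar\eta .$$
Define $A_i$ and $z_i$ for $i=2,3,4$ in the same way from the pairs $(m',n)$, $(m,n')$, $(m',n')$. Since $W\ll x^\eps$, it is enough to show that
\begin{equation}\label{four}
\E_{1\leq t\leq T}s(A_1(t))\overline{s(A_2(t))}\,\overline{s(A_3(t))}s(A_4(t))\ll y^{-c}
\end{equation}
whenever the four values of $W$ are nonzero, apart from a proportion $O(1/y)$ of all tuples $(\mathbf v,\lambda,\mu,m,m',n,n')$.

\emph{Step 3: the exceptional tuples.} We call a tuple exceptional if $\lambda/L$ or $\mu/M$ has absolute value less than $1/y$ in some embedding. These form a proportion $O(1/y)$. We also call it exceptional if some split prime $\ell\in(y,2y]$ divides $Nz_1$, and either $\ell^2\mid Nz_1$ or
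\begin{equation}\label{others}
\ell\mid N(\kappa\eta z_2z_3z_4)\det(\lambda,\kappa)\det(\mu,\eta).
\end{equation}

Fix $\ell$ and $\rho,\rho_1,\rho_2$. The latter are units modulo $\ell$, and all the other variables have ranges longer than $\ell^2$. So the distribution of $(\lambda,\mu,\kappa,\eta,m,m',n,n')$ modulo $\ell^2$ is at most a constant times the uniform one. We identify $\OK/\ell^2\OK$ with $(\Z/\ell^2\Z)^2$. Then $\lambda,\bar\lambda,\mu,\bar\mu,\kappa,\bar\kappa,\eta,\bar\eta,m,m',n,n'$ are twelve independent variables, and $Nz_1=z_1\bar z_1$. By symmetry we may suppose that $\ell$ divides the coordinate
$$z_1=(\lambda+m\kappa)\bar\eta-\kappa(\bar\mu+n\bar\eta).$$
This polynomial is irreducible. It divides none of
$$\bar z_1,\quad z_i,\ \bar z_i\ (i\geq2),\quad\kappa,\ \bar\kappa,\ \eta,\ \bar\eta,\quad\lambda\bar\kappa-\bar\lambda\kappa,\quad\mu\bar\eta-\bar\mu\eta .$$
Two fixed coprime polynomials have a proportion $O(\ell^{-2})$ of common zeros modulo $\ell$ (see \cite{lw}). This deals with (\ref{others}) and with the case $\ell\mid\bar z_1$. If $\ell\nmid\bar\eta$ then $z_1$ is uniformly distributed modulo $\ell^2$ as $\lambda$ varies, which deals with the case $\ell^2\mid z_1$. Summing $O(\ell^{-2})$ over $\ell>y$, we find that the exceptional tuples form a proportion $O(1/y)$.

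\emph{Step 4: the remaining tuples.} Take a tuple which is not exceptional and for which the four weights are nonzero. We apply Proposition \ref{short} with $X=9LM$. The resultant is multiplicative, so
$$Q_i=\Res(A_i,\bar A_i)=\pm\Delta\det(\lambda,\kappa)\det(\mu,\eta)Nz_i .$$
The arguments $\det(\lambda,\kappa)$, $\det(\mu,\eta)$, $z_i/\rho$ of the weights are $O(HX_1)$, $O(HX_2)$, $O(HX_3)$, so Lemma \ref{support} applies to them. It shows that every prime power dividing $q_i=Q_i^2$ is $O(y^{38})$, which is (ii). It also gives a split prime $\ell\in(y,2y]$ dividing $Nz_1$, and this prime satisfies (iii) by Step 3. Finally
$$T^4\abs{Q_i}\gg T^4X_1X_2X_3^2y^{-9}\gg X^4y^{-25},\qquad\abs{NA_i(t)}\gg X^2y^{-4},$$
and the coefficients of $A_i(Tt)$ are at most $X$. This is (i), and (\ref{four}) follows. We conclude by taking $\eps$ small.
\end{proof}

\section{Estimates of sums over ideals}
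In this section we prove Theorems \ref{linear}, \ref{bilinear} and \ref{primes}.

For each narrow ideal class we fix an integral ideal in the inverse class which is composed of primes dividing $S$. Every ideal $\fn$ can then be written as $\lambda\fc_1^{-1}$, where $\fc_1$ is one of the fixed ideals and $\lambda\in\fc_1$ is totally positive. If $K$ is imaginary, $\lambda$ is determined up to a root of unity. If $K$ is real, we take $\lambda$ in a fixed half-open sector which is a fundamental domain for the totally positive units. In both cases $\abs\lambda\ll(N\fn)^{1/2}$. Writing likewise $\fm=\mu\fc_2^{-1}$ and taking $\fc=\fc_1\fc_2$, we have by (\ref{sF})
\begin{equation}\label{translate}
F(\fm\fn)=s(\lambda\mu).
\end{equation}

\begin{proof}[Proof of Theorem \ref{linear}]
Take $\tau=1/(6E)$, so that $y^{2E}=x^{1/3}$. Let $N\fm\leq y^{1/2}$. We may assume that $\fm$ is admissible, since otherwise the sum vanishes. Then $\fm$ is prime to $\fc_1$, so $s(\lambda\mu)\neq0$ forces $\lambda\in\fc_1$. By (\ref{translate}) the sum over one class is therefore a constant multiple of the sum of $s(\lambda\mu)$ over all $\lambda\in\OK$ in a region. This region is a disc if $K$ is imaginary. If $K$ is real it is the part of the sector where $N\lambda\leq ZN\fc_1$, which is a difference of two convex sets. Proposition \ref{typeone}, with $L\asymp(x/N\fm)^{1/2}$, gives the bound $O(xy^{-c}/N\fm)$.
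\end{proof}

\begin{proof}[Proof of Theorem \ref{bilinear}]
Take $\tau=\varpi/(4E)$. Split $\fm$ and $\fn$ into narrow classes and choose one generator for each ideal. By (\ref{translate}) the result follows from Proposition \ref{typetwo} with $L\asymp M_2^{1/2}$ and $M\asymp M_1^{1/2}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{primes}]
Let $\delta_1$ be the exponent in Theorem \ref{linear} and put $U=x^{\delta_1/2}$. Let $\Lambda$ and $\mu_K$ be the von Mangoldt and M\"obius functions on ideals. A subscript will indicate a restriction on the norm. Vaughan's identity reads
$$\Lambda=\Lambda_{\leq U}+\mu_{K,\leq U}*\log N-\mu_{K,\leq U}*\Lambda_{\leq U}*1+\mu_{K,>U}*\Lambda_{>U}*1 .$$
We multiply by $F(\fa)$ and sum over $N\fa\leq x$. The first term contributes $O(U)$. The second and third contribute $O(x^{1-\delta_1+\eps})$ by Theorem \ref{linear} and partial summation.

The fourth term is a bilinear sum with coefficients $O(x^\eps)$, taken over $N\fm,N\fn>U$ with $N\fm N\fn\leq x$. We split it into dyadic ranges. The condition $N\fm N\fn\leq x$ is removed at the cost of a factor $O(\log x)$ by \cite[Lemma 13.11]{ik}, which only multiplies the coefficients by $(N\fm)^{it}$ and $(N\fn)^{it}$. Theorem \ref{bilinear} then applies with $\varpi=\delta_1/2$.

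Hence for some $\delta_2=\delta_2(k)>0$ we have
$$\sum_{N\fa\leq x}\Lambda(\fa)F(\fa)\ll x^{1-\delta_2}\qquad(\norm h\leq x^{\delta_2}).$$
The higher powers of primes contribute $O(x^{1/2+\eps})$. Partial summation over $[x^{1/2},x]$ removes the logarithm and gives the theorem with $\delta=\min(\delta_2/2,1/3)$.
\end{proof}

\section{The distribution of the roots}
It remains to pass from Weyl sums to counting. The admissible prime ideals are those of degree one which do not divide $S$. For $p\nmid S$ the map $\fp\mapsto\nu(\fp)$ is a bijection from the admissible primes above $p$ to the roots of $f$ modulo $p^k$. For a narrow ray class $C$ modulo $S$, let $\mathcal P_C(x)$ be the set of admissible primes in $C$ of norm at most $x$.

\begin{theorem}\label{classes}
There is a $\delta=\delta(k)>0$ such that for every $C$ and every box $B\subseteq[0,1)^k$
$$\#\{\fp\in\mathcal P_C(x)\mid[N\fp,\nu(\fp)]\in B\}=\vol(B)\,\#\mathcal P_C(x)+O(x^{1-\delta}).$$
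\end{theorem}
\begin{proof}
Let $h\in\Z^k$ be nonzero, and let $h_{k'}$ be its last nonzero coordinate. We apply Theorem \ref{primes} with $k'$ in place of $k$ and use the orthogonality of the characters $\xi$. For some $\delta_0=\delta_0(k)>0$ this gives
$$\sum_{\fp\in\mathcal P_C(x)}e\big(h\cdot[N\fp,\nu(\fp)]\big)\ll x^{1-\delta_0}\qquad(0<\norm h\leq x^{\delta_0}).$$
By the Erd\H os--Tur\'an--Koksma inequality \cite[Theorem 1.21]{dt} the error in the theorem is $O(x^{1-\delta_0}(\log x)^k)$.
\end{proof}

Summing over $C$ we obtain Theorem \ref{main}.

For Theorem \ref{kloosterman} we use Sali\'e's evaluation (see \cite[\S12.3]{ik}). If $k\geq2$, $p\nmid2ab$ and $u^2\equiv ab\pmod{p^k}$, then
$$S(a,b;p^k)=2p^{k/2}\,\Re\left(\epsilon\left(\frac up\right)^ke\left(\frac{2u}{p^k}\right)\right),$$
where $\epsilon=1$ or $i$ according as $p^k\equiv1$ or $3\pmod4$. We take $\theta=2\sqrt{ab}$, so that $\nu(\fp)\equiv2u$ with $u\equiv\sqrt{ab}\pmod{\fp^k}$. The factor $\epsilon\left(\frac up\right)^k$ is determined by the Frobenius of $\fp$ in the abelian extension $K(i,\sqrt[4]{ab})$ of $K$. If $S$ is sufficiently divisible it is therefore constant on each ray class. On a given class the condition $\vartheta_p\in I$ then says that $\nu(\fp)/p^k$ lies in two fixed arcs of $\R/\Z$ of total length $\abs I/\pi$. Apart from finitely many exceptions, each $p$ with $\left(\frac{ab}p\right)=1$ lies below exactly two admissible primes. So Theorem \ref{classes} gives Theorem \ref{kloosterman}.

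The power saving also shows that the values of $f$ sometimes have very large prime power divisors.

\begin{corollary}
For every $k$ there is a $\delta'>0$ such that, for infinitely many positive integers $n$, the value $f(n)$ is divisible by the $k$th power of a prime $p$ with $p^k>n^{1+\delta'}$.
\end{corollary}
\begin{proof}
Apply Theorem \ref{main} to the box in which the last coordinate is less than $x^{-\delta/2}$. This gives $\gg x^{1-\delta/2}/\log x$ pairs $(p,\nu)$ with $p\leq x$ and $\nu<p^kx^{-\delta/2}\leq p^{k-\delta/2}$. Each $\nu$ occurs with only finitely many $p$, and the claim follows.
\end{proof}

\end{document}
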